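\documentclass[11pt,letterpaper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Mal}{\operatorname{Mal}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\enc}{\operatorname{enc}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\ut}{\mathfrak{ut}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\bl}{{\circ}}
\newcommand{\lr}{\leftrightarrow}

\begin{document}

\title{The finiteness problem for nilpotent completions of fundamental groups}
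\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Malcev Lie algebras, lower central series, rational dichotomy, pro-$p$ groups, Adian--Rabin theorem, quadratic algebras}
\subjclass[2020]{20F10, 20F14, 20F40, 20E18, 55P62, 16S37}

\begin{abstract}
We show that no algorithm decides whether a finitely presented group has a finite-dimensional Malcev Lie algebra, a largest nilpotent quotient, or a finite pro-$p$ completion. From a Turing machine we build a group whose lower central series stabilizes if the machine halts, and whose Malcev Lie algebra otherwise contains every countably based pronilpotent Lie algebra. This gives an Adian--Rabin theorem for nilpotent completions. We also show that the dichotomy between elliptic and hyperbolic spaces has no counterpart for finitely presented groups: lower central ranks realize a wide range of prescribed intermediate growth types, and every nontrivial property of their growth type is undecidable.
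\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper takes up a basic question: can one tell whether the nilpotent quotients of a finitely presented group ever run out?

Write $\gamma_1G=G$ and $\gamma_{n+1}G=[G,\gamma_nG]$ for the lower central series, and $\Mal(G)$ for the Malcev Lie algebra, a complete Lie algebra over $\Q$. Set
\[
\phi_n(G)=\operatorname{rank}\ \gamma_nG/\gamma_{n+1}G,\qquad d_n(G)=\phi_1(G)+\dots+\phi_n(G),
\]
so that $d_n(G)$ is the dimension of the largest $n$-step nilpotent quotient of $\Mal(G)$. Each stage of this tower can be calculated from a finite presentation, for example by the nilpotent quotient algorithm \cite{Nickel}. Gadish, Ozbek, Sinha and Walter \cite{GOSW} calculate the dual tower from cochains. They show that the Hopf invariants in the zeroth Harrison cohomology of a space are dual to the Malcev Lie algebra of its fundamental group, and they give an algorithm which lists these invariants weight by weight. If some weight contributes nothing new then no later weight does, and the calculation is complete.

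\begin{question}\label{question}
Can one decide from the presentation whether this calculation ends? When it does not end, how can the numbers $d_n(G)$ grow?
\end{question}

The first answer is no, even when one is promised that the outcome is one of two extremes. Call a pronilpotent Lie algebra over $\Q$ {\bf countably based} if it is the inverse limit of a sequence of finite-dimensional nilpotent ones, and {\bf universal} if it contains a closed copy of every countably based one. We use the same terms for pro-$p$ groups, with finite $p$-groups as the building blocks.

\begin{theorem}\label{main}
There is an algorithm which, given a Turing machine $M$, produces a finite presentation of a $1$-formal group $G_M$ with the following properties.
\begin{enumerate}
\item If $M$ halts, then $\gamma_cG_M=\gamma_{c+1}G_M$ for some $c$. In particular $\Mal(G_M)$ is finite dimensional.
\item If $M$ does not halt, then $\phi_n(G_M)\geq 2^n$ for all $n$, the group $G_M$ contains every finitely generated torsion-free nilpotent group, and $\Mal(G_M)$ is universal.
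\end{enumerate}
For any prime $p$, add the $p$-th powers of the generators to the relators. The pro-$p$ completion of the resulting group is finite in the first case and universal in the second.
\end{theorem}

Machines are run on empty input. A group is {\bf $1$-formal} if its Malcev Lie algebra is the completion of a quadratic Lie algebra, one with generators in degree one and relations in degree two.

The classical way to prove such a statement is to make an entire group collapse when one word becomes trivial \cite{Adian,Rabin}. That cannot work here, since for each fixed $c$ it is decidable whether $\gamma_cG=\gamma_{c+1}G$. The collapse must occur at a depth which cannot be predicted. At that depth the halting of $M$ must kill \emph{every} commutator, including the many which do not encode any state of a computation.

\subsection{Rational homotopy theory}\label{introrht}

A simply connected finite complex is either \emph{elliptic}, with finite-dimensional rational homotopy, or \emph{hyperbolic}, with exponentially growing rational homotopy. Finitely many homotopy groups, in a range determined by the dimension, tell the two cases apart \cite[\S33]{FHT}. In \cite[\S1.4, VI and VII]{GOSW} the authors ask for analogues of this dichotomy in group theory, and whether properties such as nilpotency class can be read off from their cochain models. For fundamental groups we find that there is no finite test and no gap.

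Say that $f$ and $f'$ have the same {\bf growth type} if $f(n)\le Cf'(Cn)+C$ and $f'(n)\le Cf(Cn)+C$ for some $C$.

\begin{corollary}\label{rice}
No algorithm decides whether the Malcev Lie algebra of a finitely presented group is finite dimensional. More generally, every property of the growth type of $d_n(G)$ which holds for some but not all finitely presented groups is undecidable.
\end{corollary}

Equivalently, for a finite two-complex or a closed four-manifold one cannot decide whether the space of Hopf invariants of loops is finite dimensional, or whether the Sullivan $1$-minimal model is finitely generated.

For $J\subseteq\N=\{0,1,\dots\}$ define $g_J(n)=2^{\#\{j\in J\,:\,2^j<n\}}$.

\begin{theorem}\label{growth}
Let $J\subseteq\N$ be an infinite set with bounded gaps, such that membership of $j$ can be decided in time polynomial in $j$. There is a finitely presented $1$-formal group $G$ for which $d_n(G)$ has the growth type of $\exp(g_J(n))$.
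\end{theorem}

This includes $\exp(n^\alpha)$ for every rational $0<\alpha<1$, as well as $\exp(n/\log n)$ and many oscillating types. In Corollary~\ref{exponents} we deduce exactly which exponents $\alpha$ occur.

\subsection{Combinatorial group theory}\label{introgroups}

The Adian--Rabin theorem as usually stated is false for nilpotent completions, as being trivial and being abelian are decidable for them. It holds once the positive witness is replaced by the class of all finite objects.

\begin{corollary}\label{adianrabin}
Let $\mathcal P$ be an isomorphism-invariant property of pronilpotent Lie algebras over $\Q$. Suppose that all finite-dimensional ones have $\mathcal P$, and that some countably based one is not a closed subalgebra of any algebra with $\mathcal P$. Then no algorithm decides from a finite presentation of $G$ whether $\Mal(G)$ has $\mathcal P$.

For each prime $p$ the same holds for pro-$p$ completions, with finite $p$-groups in place of finite-dimensional Lie algebras.
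\end{corollary}

Thus it is undecidable whether $\Mal(G)$ is solvable, satisfies a polynomial identity, or contains a nonabelian free Lie algebra. It is undecidable whether the pro-$p$ group given by finitely many generators and relator words is finite, $p$-adic analytic, or virtually torsion-free.

\begin{corollary}\label{others}
It is undecidable whether
\begin{enumerate}
\item a finitely presented group has a largest nilpotent quotient;
\item a quadratic Lie algebra over $\Q$ is finite dimensional;
\item a quadratic associative algebra over a fixed field, given by relations with coefficients $0,\pm1$, is finite dimensional.
\end{enumerate}
No computable function of the length of a presentation bounds the nilpotency class of the Malcev Lie algebra when that class is finite, or the order of the pro-$p$ completion when that order is finite.
\end{corollary}

The undecidability statements for groups persist for small cancellation presentations; see Section~\ref{rips}.

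\subsection{Relation to other work and future directions}\label{related}

The closest theorem in statement is that of Bridson and Wilton \cite{BW}, that triviality of the profinite completion is undecidable. For nilpotent completions triviality is decided by the abelianization, and finiteness is the problem which takes its place. Earlier undecidability results in the nilpotent and graded settings include those of Kharlampovich \cite{Kharlampovich} on the universal theory of finite nilpotent groups and of Anick \cite{Anick} on Hilbert series. For odd $p$ a finitely presented universal pro-$p$ group was already known, namely the Nottingham group \cite{Camina,Ershov}. Quadratic associative algebras of intermediate growth were also known \cite{Kocak}.

The closest work in method is OpenAI's construction of an infinite-dimensional finitely presented nil algebra \cite{OpenAI}. It adapts the fixed-point tile sets of Durand, Romashchenko and Shen \cite{DRS} to a hierarchy of word relations in which each level simulates the next. We take that idea from these papers, and the conclusions of our Simulation Lemma correspond to the first two parts of \cite[Proposition~2.2]{OpenAI}. The hierarchy there is a fixed one, built to survive at all levels, with rules of length up to ten. We need one which depends on a machine, has all rules of length two, and carries a prescribed density of information. So we give a different and self-contained construction, based on Bennett's reversible computation \cite{Bennett}. Our passage from algebras to groups is a positively graded variant of the presentations of Steinberg groups by Krsti\'c and McCool \cite{KM}.

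Some questions remain. The number of generators of $G_M$ grows with $M$, and we do not know whether the finiteness problem is undecidable for two-generator groups. The groups $G_M$ are $1$-formal, as K\"ahler groups are, and it would be interesting to know whether the problem is decidable for smooth projective varieties.

\medskip

Section~\ref{definitions} attaches a group to a set of rewriting rules, and Section~\ref{central} produces universal examples. A reader who wants only the source of undecidability can go directly from Section~\ref{systems} to Sections~\ref{simulation} and~\ref{hierarchy}, which use no group theory.

\section{Definitions}\label{definitions}

\subsection{Word systems}\label{systems}

\begin{definition}
A {\bf system} $S$ consists of a finite alphabet $\Sigma$, a symmetric relation $ab\lr cd$ on two-letter words, and a set of {\bf forbidden} two-letter words.

A {\bf move} replaces two consecutive letters $ab$ of a word by $cd$, where $ab\lr cd$. We write $w\sim w'$ if $w$ and $w'$ are joined by a sequence of moves. A word is {\bf dead} if it is equivalent to one in which some two consecutive letters form a forbidden pair, and {\bf live} otherwise. Let $s_n(S)$ be the number of equivalence classes of live words of length $n$. The system is {\bf mortal} if $s_n(S)=0$ for all large $n$.
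\end{definition}

Subwords of live words are live, and so are all words of length at most one. The graded ring
\[
A(S)=\Z\langle\Sigma\rangle\big/\bigl(ab-cd\text{ for }ab\lr cd,\quad ab\text{ for }ab\text{ forbidden}\bigr)
\]
is additively free on the live classes. Indeed, the first relations identify equivalent words and the second delete the dead classes.

The {\bf product} $S\times S'$ has alphabet $\Sigma\times\Sigma'$, so that a word has two tracks. A move is a move on one track which leaves the other unchanged, and a pair is forbidden if either of its tracks is. A live class of the product is thus a pair of live classes of equal length.

\subsection{The group of a system}\label{group}

Take fifteen indices, divided into three {\bf layers} of five, and let $\lambda(i)\in\Z/3$ be the layer of $i$. A pair $(i,j)$ is {\bf admissible} for a nonempty word $w$ if $i\ne j$ and $\lambda(j)-\lambda(i)\equiv|w|$. We use $[x,y]=xyx^{-1}y^{-1}$.

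\begin{definition}
The group $G(S)$ has generators $x_{ij}(a)$, for $a\in\Sigma$ and $(i,j)$ admissible for $a$, and relations
\begin{align}
[x_{ij}(a),x_{kl}(b)]&=1 &&\text{if } j\ne k\text{ and } i\ne l,\tag{R1}\\
[x_{ij}(a),x_{jk}(b)]&=[x_{il}(c),x_{lk}(d)] &&\text{if } ab=cd\text{ as words or } ab\lr cd,\tag{R2}\\
[x_{ij}(a),x_{jk}(b)]&=1 &&\text{if } ab\text{ is forbidden}.\tag{R3}
\end{align}
The group $G_p(S)$ is the quotient by the $p$-th powers of the generators.
\end{definition}

In (R2) and (R3) the indices $i$ and $k$ lie in different layers, so they are distinct. With $e_{ij}$ denoting matrix units, we therefore have a homomorphism
\[
\psi\colon G(S)\longrightarrow \mathrm{GL}_{15}(A(S)),\qquad x_{ij}(a)\longmapsto 1+a\,e_{ij}.
\]

We will use the following identity twice. Let $X,Y,Z$ be elements of a group. If $X$ commutes with $Z$, and $[Y,Z]$ commutes with both $[X,Y]$ and $Z$, then
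\begin{equation}\label{assoc}
[X,[Y,Z]]=[[X,Y],Z].
\end{equation}
To see this put $s=[X,Y]$ and $t=[Y,Z]$. Then $XtX^{-1}=[sY,Z]=sts^{-1}[s,Z]=[s,Z]\,t$.

\begin{lemma}\label{roots}
There are {\bf root elements} $x_{ij}(w)\in\gamma_{|w|}G(S)$, for all nonempty words $w$ and admissible $(i,j)$, which extend the generators and satisfy
\begin{align}
[x_{ij}(u),x_{kl}(v)]&=1&&\text{if } j\ne k\text{ and }i\ne l,\tag{S1}\\
[x_{ij}(u),x_{jk}(v)]&=x_{ik}(uv)&&\text{if } i\ne k.\tag{S2}
\end{align}
The element $x_{ij}(w)$ depends only on the class of $w$, is trivial if $w$ is dead, and has image $1+w\,e_{ij}$ under $\psi$.
\end{lemma}

\begin{proof}
Relation (R2) defines root elements for words of length two. Let $m\ge3$, and suppose that they are defined for words shorter than $m$, with (S2) holding when $|uv|<m$.

Then (S1) holds whenever $|u|<m$ and $|v|<m$, by induction on $|u|+|v|$. If both are letters it is (R1). Otherwise, say $u=u'u''$ with both factors nonempty. Choose $h\notin\{i,j,k,l\}$ in the layer $\lambda(i)+|u'|$. Then $x_{ij}(u)=[x_{ih}(u'),x_{hj}(u'')]$, and both entries commute with $x_{kl}(v)$.

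Now let $|w|=m$ and let $(i,k)$ be admissible for $w$. For $0<r<m$ and $j\notin\{i,k\}$ in the layer $\lambda(i)+r$, write $w=uv$ with $|u|=r$ and put $C(r,j)=[x_{ij}(u),x_{jk}(v)]$. Suppose $r<r'$ and $j\ne l$. Cut $w=w_1w_2w_3$ at $r$ and $r'$, and take $X=x_{ij}(w_1)$, $Y=x_{jl}(w_2)$, $Z=x_{lk}(w_3)$. The hypotheses of (\ref{assoc}) are cases of (S1) already proved, so $C(r,j)=C(r',l)$. There are at least two values of $r$ and at least three indices for each, so all the $C(r,j)$ coincide. Their common value defines $x_{ik}(w)$ and completes the induction.

The last sentence of the lemma follows from (S2) by induction on length, starting from (R2) and (R3). For the inductive step, split off a first or last letter which does not belong to the moved or forbidden pair.
\end{proof}

\section{Central example: a counter and universal groups}\label{central}

The {\bf counter system} $B$ has letters $\up,\dn,\bl,\#$, with moves and forbidden pairs
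\[
\dn\up\lr\bl\bl,\qquad \dn\bl\lr\bl\dn,\qquad \bl\up\lr\up\bl;\qquad\qquad \dn\#\ \text{ and }\ \#\up\ \text{ forbidden}.
\]
The ring $A(B)$ acts on the free abelian group with basis $v_0,v_1,\dots$. The letter $\up$ raises the index, $\dn$ lowers it and kills $v_0$, the letter $\bl$ acts as the identity, and $\#$ projects onto $\Z v_0$. A word which acts nontrivially is live. We record three consequences of the definition.
\begin{enumerate}[(B1)]
\item The $2^n$ words of length $n$ in $\bl$ and $\#$ are live. They are inequivalent, as no move involves $\#$.
\item If $r\ne s$ then $\#\dn^r\up^s\#$ is dead. It is equivalent to $\#\bl^{2s}\dn^{r-s}\#$ if $r>s$, and to $\#\up^{s-r}\bl^{2r}\#$ if $r<s$.
\item The word $\up^r\#\#\dn^{r+1}$ sends $v_{r+1}$ to $v_r$ and kills the other basis vectors.
\end{enumerate}

\begin{theorem}\label{universal}
If $S$ is not mortal, then $G=G(S\times B)$ contains every finitely generated torsion-free nilpotent group. Moreover $\Mal(G)$ is universal, as is the pro-$p$ completion of $G_p(S\times B)$ for every $p$.
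\end{theorem}

\begin{proof}
By K\"onig's lemma $S$ has a right-infinite word all of whose finite subwords are live. Cut it into consecutive pieces of lengths $2r+3$ for $r=1,2,\dots$. Let $y_r$ be the word in $S\times B$ whose first track is the $r$-th piece and whose second track is $\up^r\#\#\dn^{r+1}$. By (B2), $y_ry_s$ is dead unless $s=r+1$. By (B3) the words $y_r\cdots y_{s-1}$, for $r<s$, are live and pairwise inequivalent.

Choose indices $i_1,i_2,\dots$ so that $(i_r,i_{r+1})$ is admissible for $y_r$ and any four consecutive indices are distinct. Put $z_r=x_{i_ri_{r+1}}(y_r)$.

We claim that $z_r$ and $z_s$ commute when $|r-s|\ge2$, even if their indices overlap. Write $z_r=x_{ij}(y_r)$ and $z_s=x_{kl}(y_s)$. Cut $y_r=y'y''$ between its two letters $\#$, and choose $h\notin\{i,j,k,l\}$ so that $z_r=[x_{ih}(y'),x_{hj}(y'')]$. If $i\ne l$ then $x_{ih}(y')$ commutes with $z_s$ by (S1). If $i=l$ then $[z_s,x_{ih}(y')]=x_{kh}(y_sy')$, which is trivial because the second track contains $\#\dn^{s+1}\up^r\#$. In the same way $x_{hj}(y'')$ commutes with $z_s$, since $y''y_s$ is dead. This proves the claim.

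Let $\UT_n$ denote the group of upper unitriangular matrices, and let $U=\bigcup_n\UT_n(\Z)$. By (S1) and (S2), any three consecutive $z_r$ are the images of the standard generators under a homomorphism from $\UT_4(\Z)$. Lemma~\ref{unitriangular} in the Appendix now gives a homomorphism $\iota\colon U\to G$ with $\iota(1+e_{r,r+1})=z_r$.

Define a linear map from strictly upper triangular matrices to $15\times15$ matrices over $A(S\times B)$ by
\[
\theta\Bigl(\sum_{r<s}c_{rs}e_{rs}\Bigr)=\sum_{r<s}c_{rs}\;y_r\cdots y_{s-1}\;e_{i_ri_s}.
\]
By the first paragraph $\theta$ is multiplicative and injective, with coefficients in $\Z$, $\Q$ or $\F_p$. Only finitely many terms lie in each degree, so $\theta$ extends continuously and injectively to infinite sums, with values in matrices over the degree completion. We have $\psi\iota(1+N)=1+\theta(N)$, because this holds on generators. So $\iota$ is injective. Every finitely generated torsion-free nilpotent group embeds in some $\UT_n(\Z)$ \cite{Hall}, which proves the first assertion.

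Since $z_r\in\gamma_{2r+3}G$, every nilpotent quotient of $G$ kills all $z_r$ with $r\ge n$, for some $n$. The map from $U$ to that quotient then factors through the projection of $U$ onto its upper left corner $\UT_n(\Z)$. Taking Malcev Lie algebras and inverse limits gives a continuous homomorphism
\[
\ut_\infty(\Q)=\varprojlim\ut_n(\Q)\longrightarrow\Mal(G)
\]
from the Lie algebra of all strictly upper triangular matrices. Its composite with the map induced by $\psi$ agrees with $\theta$ on the topological generators $e_{r,r+1}$, so it is injective. A continuous injection of pro-finite-dimensional vector spaces is a closed embedding. By Birkhoff's theorem \cite{Birkhoff} each finite-dimensional nilpotent Lie algebra embeds in some $\ut_n(\Q)$. Hence each countably based one is a closed subalgebra of a countable product of these, which lies in $\ut_\infty(\Q)$ as block diagonal matrices.

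Finally consider $G_p(S\times B)$. When $[x,y]$ commutes with $x$ we have $[x,y]^p=[x^p,y]$. By induction, all root elements, and then all the elements $\iota(1+e_{rs})$, have trivial $p$-th power in this quotient. As above, $\iota$ induces a continuous map from $\varprojlim\UT_n(\F_p)$ to the pro-$p$ completion, and $\theta$ over $\F_p$ shows that it is injective. Every finite $p$-group embeds in some $\UT_n(\F_p)$, so block diagonal matrices again finish the proof.
\end{proof}

\section{Structural theorems}\label{structural}

We first show that the lower central series of $G(S)$ counts live words. We then show how one system can simulate another with a larger alphabet, and iterate this to make mortality depend on a Turing machine.

\subsection{The lower central series}\label{lcs}

\begin{theorem}\label{ranks}
For every system $S$, the abelian group $\gamma_nG(S)/\gamma_{n+1}G(S)$ has rank at least $s_n(S)$ and is generated by at most $75\bigl(s_n(S)+|\Sigma|\,s_{n-1}(S)\bigr)$ elements. The group $G(S)$ is $1$-formal.
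\end{theorem}

\begin{proof}
Work in the Lie ring $\gr=\bigoplus\gamma_n/\gamma_{n+1}$, where (S1) and (S2) hold for brackets. The map $\psi$ sends $\gamma_n$ to matrices congruent to $1$ modulo degree $n$. Taking the degree $n$ term is thus a homomorphism on $\gr_n$, and it sends $x_{ij}(w)$ to $w\,e_{ij}$. This gives the lower bound.

Let $R_n\subseteq\gr_n$ be the span of the root elements of length $n$. Let $H_n$ be the span of the brackets $[x_{ij}(a),x_{ji}(v)]$ with $a$ a letter and $|v|=n-1$. These occur only when $3$ divides $n$. There are at most $75$ admissible pairs for any word, so for the upper bound it suffices to show that $\gr_n=R_n+H_n$. Now $\gr_{n+1}=[\gr_1,\gr_n]$, and $[\gr_1,R_n]\subseteq R_{n+1}+H_{n+1}$ by (S1) and (S2). It remains to prove that $[\gr_1,H_n]\subseteq R_{n+1}$.

Let $x=x_{kl}(b)$ be a generator. If $\{k,l\}\ne\{i,j\}$ and $|u|+|v|=n$, then
\begin{equation}\label{diagonal}
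\bigl[x,[x_{ij}(u),x_{ji}(v)]\bigr]\in R_{n+1}.
\end{equation}
Indeed, expand by the Jacobi identity. Each inner bracket is zero or, up to sign, a root element with an index outside $\{i,j\}$. So (S1) or (S2) applies to the outer bracket as well.

Suppose instead that $\{k,l\}=\{i,j\}$, and consider a spanning element $[x_{ij}(a),x_{ji}(v)]$ of $H_n$. As $n\ge3$ we can write $x_{ji}(v)=[x_{jh}(v'),x_{hi}(v'')]$ with $h\notin\{i,j\}$. The Jacobi identity gives
\[
[x_{ij}(a),x_{ji}(v)]=[x_{ih}(av'),x_{hi}(v'')]-[x_{jh}(v'),x_{hj}(v''a)],
\]
and (\ref{diagonal}) applies to both terms.

For $1$-formality, let $\mathfrak L$ be the quadratic Lie algebra over $\Q$ presented by (R1)--(R3), read as Lie relations. In $\mathfrak L$ the element $[x_{ij}(a),x_{jk}(b)]$ commutes with both of its entries: change its middle index by (R2), and apply (R1). By the Baker--Campbell--Hausdorff formula, the exponentials of the generators then satisfy the group relations. So we obtain a filtered map $\Mal(G(S))\to\widehat{\mathfrak L}$. The associated graded of the source is $\gr\otimes\Q$ \cite[Appendix A]{Quillen}, which is a quotient of $\mathfrak L$. The composite $\mathfrak L\to\gr\otimes\Q\to\mathfrak L$ fixes the generators, so both maps are isomorphisms. By completeness $\Mal(G(S))\cong\widehat{\mathfrak L}$.
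\end{proof}

\subsection{The Simulation Lemma}\label{simulation}

A system has {\bf width} $\ell$ if its alphabet is $\{0,1\}^\ell$ and every move preserves the first bit at each of its two positions. A letter is {\bf marked} if its first bit is $1$. Marks will matter only in Section~\ref{examples}.

We store a letter in a {\bf block} of $L>2\ell$ cells, each holding one bit, with addresses $0,\dots,L-1$. The first $\ell$ addresses hold the {\bf data}, the next $\ell$ hold a {\bf guess}, and the rest are {\bf work} addresses. A move will be carried out by a head which sweeps back and forth over two adjacent blocks, carrying a register of $\nu$ bits.

\begin{definition}
Let $h(t)$ be the distance from $t$ to the nearest multiple of $4L-2$. A {\bf sweep} consists of a multiple $T\ge2(4L-2)$ of $4L-2$ and permutations $f_0,\dots,f_{T-1}$ of $\{0,1\}^\nu\times\{0,1\}$. It defines a permutation $\Phi$ of $\{0,1\}^\nu\times\{0,1\}^{2L}$, by applying $f_t$ to the register and the bit at position $h(t)$, for $t=0,\dots,T-1$ in turn.

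Write $\langle ab;cd\rangle$ for the state in which the two blocks have data $a,b$ and guesses $c,d$, while the register and all work bits are zero. The sweep {\bf implements} a system $S$ of width $\ell$ if the following hold for all $a,b,c,d$.
\begin{itemize}
\item If $ab$ is forbidden, then $\Phi\langle ab;cd\rangle$ has zero register and some nonzero work bit.
\item If $ab$ is not forbidden, then $\Phi\langle ab;cd\rangle$ is $\langle cd;ab\rangle$ when $ab\lr cd$, and $\langle ab;cd\rangle$ otherwise.
\end{itemize}
\end{definition}

From any sweep and any set $\Lambda$ of addresses we now build a system $S'$. Call a time $0\le t\le T$ {\bf early} if $t\le2L-1$, {\bf late} if $t\ge T-(2L-1)$, and {\bf middle} otherwise. The head takes possession of its two blocks at early times and gives them up at late times.

\smallskip\noindent\emph{Letters.} A letter of $S'$ consists of an address $x\in\Z/L$, a block mark $\mu\in\{0,1\}$, a bit, and one of the statuses
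\[
\mathrm{idle},\qquad \mathrm{left}(y)\ \ (0\le y<2L-1),\qquad \mathrm{right}(y)\ \ (0<y\le 2L-1),\qquad \mathrm{head}(t,\rho),
\]
where $0\le t\le T$ and $\rho\in\{0,1\}^\nu$ is the register. The {\bf position} of a non-idle letter is $y$ or $h(t)$, and is required to be congruent to $x$ modulo $L$. The letter is marked if $\mu=1$ and $x\in\Lambda$.

\smallskip\noindent\emph{Moves.} These are the following and their inverses. None changes an address or a block mark. The first two involve one letter, and are made into two-letter moves by adding an arbitrary unchanged neighbor on either side.
\begin{enumerate}[(M1)]
\item Flip the bit of an idle letter with a guess address.
\item Change the status of an idle letter of address $0$ to $\mathrm{head}(0,0)$ or to $\mathrm{head}(T,0)$.
\item Advance a head from time $t$ to time $t+1$. Apply $f_t$ to its register and bit, and pass the head, with the new register, to the neighboring letter in the direction of $h(t+1)$. That neighbor keeps its bit, and must have address $h(t+1)$ modulo $L$.

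For a step to the right, the neighbor must be idle if $t+1$ is early and $\mathrm{right}(h(t+1))$ otherwise. The vacated letter becomes $\mathrm{left}(h(t))$.

For a step to the left, the neighbor must be $\mathrm{left}(h(t+1))$. The vacated letter becomes idle if $t$ is late and $\mathrm{right}(h(t))$ otherwise.
\end{enumerate}

\smallskip\noindent\emph{Forbidden pairs.} A letter {\bf continues} if it is a left letter, or if it is a right letter or a middle-time head with position less than $2L-1$. A letter is {\bf attached} if it is non-idle with positive position. A pair $\xi\eta$ is forbidden unless it satisfies all of the following.
\begin{enumerate}[(F1)]
\item The address of $\eta$ is one more than that of $\xi$. Their block marks agree, unless $\eta$ has address~$0$.
\item The letter $\xi$ continues if and only if $\eta$ is attached. In that case the position of $\eta$ is one more than that of $\xi$, and $\eta$ is a right letter exactly when $\xi$ is not a left letter.
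\item Neither letter is {\bf faulty}. The faulty letters are the idle letters with a work address and bit $1$, the idle letters of address $0$ whose bit differs from $\mu$, and the heads at time $0$ or $T$ with nonzero register.
\end{enumerate}

For $a\in\{0,1\}^\ell$ let $\enc(a)$ be the block of idle letters with data $a$, zero guess and work bits, and block mark equal to the first bit of $a$. Extend $\enc$ to words by concatenation.

\begin{lemma}[Simulation Lemma]\label{simlemma}
Suppose that the sweep implements $S$.
\begin{enumerate}
\item If $w\sim w'$ are live in $S$, then $\enc(w)\sim\enc(w')$.
\item A word $w$ is live in $S$ if and only if $\enc(w)$ is live in $S'$.
\item Every live word of $S'$ is equivalent to some $u\,\enc(w)\,v$, with $w$ live and $|u|,|v|<3L$.
\end{enumerate}
\end{lemma}

Part (3) is what handles words that no computation produces. The key to it is that each head carries its own clock and each step is invertible, so every head can be run to an end of its sweep.

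\begin{proof}
Suppose two adjacent blocks of $\enc(w)$ hold a pair $ab$ which is not forbidden, and that $ab\lr cd$. Write $cd$ into the guesses by (M1), create a head at time $0$ by (M2), advance it to time $T$, remove it, and erase the guesses. This replaces $\enc(ab)$ by $\enc(cd)$, which proves (1). If $w$ is dead, follow a shortest sequence of moves to a word containing a forbidden pair, and run the sweep over that pair. This leaves a faulty work letter, so $\enc(w)$ is dead.

For the remaining claims we describe the words satisfying (F1) and (F2). A {\bf segment} at time $t$ is a word with statuses
\[
\mathrm{left}(0)\ \cdots\ \mathrm{left}(h(t)-1)\ \ \mathrm{head}(t,\rho),
\]
followed, if $t$ is a middle time, by $\mathrm{right}(h(t)+1)\cdots\mathrm{right}(2L-1)$. A word is {\bf regular} if it satisfies (F1) and is a concatenation of idle letters and segments. Regular words satisfy (F2). Conversely, take a word satisfying (F1) and (F2), and cut it after each letter which does not continue. The pieces have length at most $2L$, and all but possibly the first and the last are idle letters or segments. So the word becomes regular after deleting at most $2L$ letters from each end.

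Moves preserve regularity. The move (M2) exchanges an idle letter with a segment of length one. The move (M3) exchanges a segment at time $t$ with one at time $t+1$. It absorbs or releases one idle letter if both times are early or both are late, and otherwise both segments have length $2L$.

To {\bf resolve} a segment, run its head backward to time $0$ if its time is early or middle, and forward to time $T$ if its time is late. These moves are always available, and involve only letters of the segment. The result is a head followed by idle letters. Call the register of this head the {\bf residue} of the segment. The {\bf resolution} of a regular word is the word of idle letters obtained by resolving every segment and declaring the heads idle.

We can now prove (3). Words of length at most one need no argument, so let $W$ be live of length at least two. It satisfies (F1) and (F2), so it is regular apart from at most $2L$ letters at each end. Resolve the segments of the regular part. As $W$ is live no faulty letter can appear, so the residues vanish and the heads can be removed by (M2). Erase the guesses. Again no letter is faulty, so each complete block in this part has the form $\enc(a)$. Assigning incomplete blocks to the two ends gives $W\sim u\,\enc(w)\,v$ with $|u|,|v|<3L$, where $w$ may be empty. The subword $\enc(w)$ is live, and so $w$ is live by the first paragraph.

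It remains to show that $\enc(w)$ is live when $w$ is. Let $\mathcal W$ be the set of regular words whose residues all vanish and whose resolution agrees, apart from guess bits, with $\enc(w')$ for some $w'\sim w$. It contains $\enc(w)$. An idle letter of a regular word appears unchanged in the resolution, and the register of a head at time $0$ or $T$ is its residue. So no word of $\mathcal W$ contains a forbidden pair, and it suffices to show that $\mathcal W$ is closed under moves.

The move (M1) changes one guess bit of the resolution. The move (M2) creates or removes a segment of residue zero and preserves the resolution. By the definition of resolving, (M3) preserves resolution and residues, except for the step between the last middle time and the first late time. That step applies $\Phi^{\pm1}$ to the residue of one segment together with two adjacent blocks of the resolution. Let $ab$ be the pair of letters of $w'$ in these blocks, and put
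\[
\mathcal X=\bigl\{\langle a'b';cd\rangle : a'b'\sim ab,\ \ c,d\text{ arbitrary}\bigr\}.
\]
Since $w$ is live, none of the pairs $a'b'$ is forbidden. Hence $\Phi(\mathcal X)\subseteq\mathcal X$. As $\Phi$ is injective and $\mathcal X$ is finite, also $\Phi^{-1}(\mathcal X)=\mathcal X$. Moves of $S$ preserve first bits, so the block marks remain correct. Thus this step too preserves $\mathcal W$.
\end{proof}

\subsection{A hierarchy which can stop}\label{hierarchy}

Fix a set $J$ as in Theorem~\ref{growth}. For Theorem~\ref{main} one may take $J=\N$. Put
\[
L_k=8^k,\qquad \kappa_k=\tfrac32k(k-1),\qquad N_k=2^{\kappa_k},
\]
so that $N_{k+1}=L_kN_k$. Let $\Lambda_k$ be the set of $0\le x<L_k$ whose binary digit of weight $2^i$ vanishes whenever $\kappa_k+i\notin J$.

To {\bf pad} a system is to add letters which take part in no moves, forbidding all pairs that contain them. Live words of length at least two contain no such letters, so the Simulation Lemma remains true when $S'$ is padded.

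\begin{theorem}\label{tower}
From a Turing machine $M$ one can compute an integer $k_1$ and systems $S_k$ of width $k^2$, for $k\ge k_1$, with the following properties.
\begin{enumerate}
\item If $M$ halts within $k$ steps, then every pair in $S_k$ is forbidden.
\item Otherwise $S_k$ is, up to padding, the system built from $\Lambda_k$ and a sweep with block length $L_k$ which implements $S_{k+1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a deterministic one-tape universal machine $\mathsf U$ with polynomial slowdown. We use it for programs with two output bits. It leaves these in its first two cells, and its configuration does not change after it halts.

We first define a system $S(P,M,k)$ for an arbitrary program $P$, whenever $k$ exceeds an absolute constant and the codes of $P$ and $M$ have length at most $k$. Let $\ell=(k+1)^2$ and $L=L_k$. Consider two blocks with data $a,b$ and guesses $c,d$. Form the table of the first $2^k$ steps of $\mathsf U$, running the program $P$ on the input $(P,M,1^{k+1},a,b,c,d)$. This table has $O(4^k)$ bits. Assign to them, row by row, work addresses of the first block. Reserve two further work bits, called the \emph{alarm} and the \emph{flag}.

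By a \emph{gate} we mean an operation which adds to one bit, modulo two, a Boolean function of at most $\nu$ other bits. Each bit in the first row of the table depends on at most one bit of $a,b,c,d$. Each later bit is a fixed function of at most three entries in the previous row. So for a suitable absolute constant $\nu$, a sequence of gates, one for each bit, writes the table into its addresses when these start at zero. The same gates in reverse order erase it. Let $Q_i(z)$ be the sequence which writes the table, adds the $i$-th output bit as read from the last row to the bit $z$, and erases the table. Our circuit is
\[
Q_1(\text{alarm}),\qquad Q_2(\text{flag}),\qquad\text{exchange data and guesses if the flag is }1,\qquad Q_2(\text{flag}).
\]
The conditional exchange takes three gates for each pair of bits.

Turn the circuit into a sweep by spending three round trips on each gate. On the outward pass of the first trip, add the input bits of the gate to separate bits of the register. On that of the second, add the required function of the register to the target bit. On that of the third, add the input bits again, which clears the register. All other $f_t$ are the identity. Then $T=O(32^k)$. Given $P,M,k$ and $t$, one finds the relevant gate and hence $f_t$ by arithmetic on numbers of $O(k)$ bits and by inspecting the input string. This takes time polynomial in $k$, and \emph{does not involve running $P$}.

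Build a system from this sweep and $\Lambda_k$. Its letters are tuples with $O(k)$ bits in all. Write each as a string of length $k^2$, with its mark first, then its fields in binary, then zeros. Pad with the remaining strings. If $M$ halts within $k$ steps, forbid all pairs in addition. The result is a system $S(P,M,k)$ of width $k^2$.

The rules (M1)--(M3) and (F1)--(F3), membership in $\Lambda_k$, and the first $k$ steps of $M$ can all be checked in time polynomial in $k$. So there is a single program $P_0$ which, on input $(P,M,1^k,a,b,c,d)$, reports in polynomial time whether $ab$ is forbidden and whether $ab\lr cd$ in $S(P,M,k)$. Choose $k_0$, independent of $M$, which exceeds the length of $P_0$ and is so large that the following holds. Whenever $k\ge k_0$ and the code of $M$ has length $|M|\le k$, the machine $\mathsf U$ finishes running $P_0$ on $(P_0,M,1^{k+1},a,b,c,d)$ within $2^k$ steps.

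Set $k_1=\max(k_0,|M|)$ and $S_k=S(P_0,M,k)$. In the circuit for $S_k$, the two output bits now report the rules of $S_{k+1}$. Started at $\langle ab;cd\rangle$, the circuit sets the alarm exactly when $ab$ is forbidden, and exchanges data and guesses exactly when $ab\lr cd$. The flag returns to zero because $\lr$ is symmetric. Thus the sweep implements $S_{k+1}$. The finitely many rules of $S_k$ can be listed by running $P_0$.
\end{proof}

\begin{corollary}\label{mortality}
The system $S_M=S_{k_1}$ is mortal if and only if $M$ halts.
\end{corollary}

\begin{proof}
Suppose $M$ halts, and let $K\ge k_1$ be least such that it does so within $K$ steps. Then $S_K$ has no live word of length two. Let $k_1\le k<K$. If the live words of $S_{k+1}$ have length at most $n$, then those of $S_k$ have length at most $L_k(n+6)$, by Lemma~\ref{simlemma}(3). By descending induction $S_{k_1}$ is mortal.

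Suppose $M$ does not halt. Any single letter of $S_K$ is live. Encoding it repeatedly gives a word of $S_{k_1}$ of length $N_K/N_{k_1}$, which is live by Lemma~\ref{simlemma}(2). Here $K$ is arbitrary.
\end{proof}

\subsection{Proving the main theorem}\label{proofmain}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $G_M=G(S_M\times B)$. Its presentation is computable from $M$, and it is $1$-formal by Theorem~\ref{ranks}.

If $M$ halts then $S_M\times B$ is mortal, so by Theorem~\ref{ranks} the quotient $\gamma_cG_M/\gamma_{c+1}G_M$ is trivial for large $c$. The same then holds for $G_p(S_M\times B)$. The largest nilpotent quotient of that group is generated by finitely many elements of order dividing $p$. It is therefore a finite $p$-group, and equals the pro-$p$ completion.

If $M$ does not halt then $S_M$ has live words of every length. By (B1) we have $s_n(S_M\times B)\ge2^n$, so $\phi_n(G_M)\ge2^n$. The other assertions are Theorem~\ref{universal}.
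\end{proof}

\begin{proof}[Proof of Corollaries~\ref{rice}, \ref{adianrabin} and \ref{others}]
Under the hypotheses of Corollary~\ref{adianrabin} no universal object has $\mathcal P$. So the completions in Theorem~\ref{main} have $\mathcal P$ exactly when $M$ halts. This also gives the first assertion of Corollary~\ref{rice}.

Given a nontrivial property of growth types, choose a finitely presented $G$ for which it has the opposite truth value to the one it has for $2^n$. We have $d_n(G\times G_M)=d_n(G)+d_n(G_M)$. If $M$ halts this has the growth type of $d_n(G)$. Otherwise it has the growth type of $2^n$, since $\phi_n\le r^n$ for any group on $r$ generators. So deciding the property would decide the halting problem.

For the three problems of Corollary~\ref{others}, use the group $G_M$, its quadratic Lie algebra $\mathfrak L$, and the ring $A(S_M)$ tensored with the field. A computable bound $c$ on the nilpotency class would decide finite dimensionality, by testing whether $\phi_{c+1}=0$. A computable bound on the order would decide finiteness, since an infinite pro-$p$ group has a quotient of every order $p^m$, and one can test for quotients of a given order.
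\end{proof}

\section{Examples, including intermediate growth}\label{examples}

\subsection{Prescribed growth}

Here we use the marks. The hierarchy itself has few live classes, and we let each marked letter carry one free bit.

\begin{proof}[Proof of Theorem~\ref{growth}]
Write $g=g_J$. This function is nondecreasing and $g(2n)\le2g(n)$. Since $J$ has bounded gaps, $g(Cn)\ge2g(n)$ for some $C$, so $g$ grows at least like a positive power of $n$.

Apply Theorem~\ref{tower} to a machine which never halts. Form a system $S$ from $S_{k_1}$ by replacing each marked letter with two copies, labeled $0$ and $1$. Moves leave the labels in their places, and labels are ignored in forbidden pairs. A live class of $S_{k_1}$ with $m$ marked letters gives exactly $2^m$ live classes of $S$. Let $G=G(S)$. Because $g(Cn)\ge 2g(n)$, it suffices to show that $\log d_n(G)$ lies between positive multiples of $g(n)$ for large $n$. By Theorem~\ref{ranks} we may replace $d_n(G)$ here by the number of live classes of $S$ of length at most $n$.

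Encode a letter of $S_k$ down to level $k_1$. An unmarked letter gives no marked letters. For a marked letter, the marked places are those $0\le x<N_k/N_{k_1}$ whose binary digit of weight $2^i$ vanishes whenever $\kappa_{k_1}+i\notin J$. There are $g(N_k)/g(N_{k_1})$ of them. For large $k$, the first $n$ letters of this live word include at least a fixed multiple of $g(n)$ marked ones. This is the lower bound.

For the upper bound, let $w_{k_1}$ be a nonempty live word of $S_{k_1}$ of length at most $n$. Apply Lemma~\ref{simlemma}(3) repeatedly to get
\[
w_k\sim u_k\,\enc(w_{k+1})\,v_k\qquad(k_1\le k\le K),
\]
where $w_K$ is nonempty and $w_{K+1}$ is empty. Put $n'=N_{k_1}n$. Then $|w_k|N_k\le n'$ for each $k$, so $N_K\le n'$ and $K=O(\sqrt{\log n})$. By Lemma~\ref{simlemma}(1), the words $u_k$ and $v_k$ determine the class of $w_{k_1}$. The logarithm of the number of such classes is therefore $O(K^38^K)=n^{o(1)}$, which is $o(g(n))$.

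It remains to bound the number of marked letters in $w_{k_1}$. For $i\le3k$, any $2^i$ consecutive addresses run once through all values of the lowest $i$ digits. So at most $g(2^iN_k)/g(N_k)$ of them lie in $\Lambda_k$. The word $u_k$ is shorter than $3L_k$ and, if it has more than one letter, its addresses are consecutive. Hence it has at most
\[
3\,g\bigl(\min(n',N_{k+1})\bigr)\big/g(N_k)
\]
marked letters, and the same holds for $v_k$. Each of these accounts for at most $g(N_k)$ marked letters at level $k_1$. The total is at most $6g(n')+6\sum_{k\le K}g(N_k)$. As $g(N_{k+1})\ge2g(N_k)$ for large $k$, this is $O(g(n))$.
\end{proof}

\begin{example}
For rational $0<\alpha\le1$, the set $J=\{j:\lfloor(j+1)\alpha\rfloor>\lfloor j\alpha\rfloor\}$ gives growth $\exp(n^\alpha)$. The complement of the powers of two gives growth $\exp(n/\log n)$.
\end{example}

Define the {\bf exponent} of $G$ to be $\limsup_n\log\log(d_n(G)+3)/\log n$. A dichotomy like the simply connected one would allow only the values $0$ and $1$.

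\begin{corollary}\label{exponents}
A number in $[0,1]$ is the exponent of a finitely presented group if and only if it is the limit superior of a computable sequence of rational numbers.
\end{corollary}

\begin{proof}
The condition is necessary because $d_n(G)$ is computable. The trivial group has exponent $0$. Let $\alpha=\limsup q_i>0$, where we may assume $\varepsilon\le q_i\le1$ for some rational $\varepsilon>0$. Take a machine which prints the $q_i$ in order, at most one per step. Let $r_j$ be the last value printed within $\log_2\log_2(j+2)$ steps, or $1$ if there is none. Each $q_i$ is the value of $r_j$ on an interval whose endpoints have ratio tending to infinity. So the averages of the $r_j$ have limit superior $\alpha$.

Let $J$ be the set of $j$ at which $\lfloor r_0+\dots+r_j\rfloor$ increases. It has bounded gaps, is decidable in time polynomial in $j$, and has upper density $\alpha$. The group of Theorem~\ref{growth} then has exponent $\alpha$.
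\end{proof}

\subsection{Small cancellation groups}\label{rips}

Given $G=\langle X\mid R\rangle$, the construction of Rips \cite{Rips} adds generators $a,b$ and sets each $r\in R$, and each conjugate $x^{\pm1}ax^{\mp1}$ and $x^{\pm1}bx^{\mp1}$ for $x\in X$, equal to a long word in $a$ and $b$. In a standard variant one also sets $a$ and $b$ themselves equal to long words. Take all the long words to be products of many commutators $[a^n,b]$, with distinct large exponents of comparable size. This effectively gives a $C'(1/6)$ presentation of a group $\Gamma$, in which $\langle a,b\rangle$ is a perfect normal subgroup with quotient $G$. Thus $\Gamma$ and $G$ have the same nilpotent quotients. It follows that Theorem~\ref{growth}, and the statements about groups in Corollaries~\ref{rice}, \ref{adianrabin} and~\ref{others}, hold within this class of word-hyperbolic groups, where the word problem is uniformly solvable.

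\appendix

\section{Relations in unitriangular groups}

The group $\UT_n(\Z)$ is presented by generators $z_{rs}=1+e_{rs}$, for $r<s$, and the relations $[z_{rs},z_{st}]=z_{rt}$ together with $[z_{rs},z_{tu}]=1$ for $s\ne t$ and $r\ne u$. The following is a form of a theorem of Biss and Dasgupta \cite{BD}. We include a proof for completeness.

\begin{lemma}\label{unitriangular}
Let $n\geq4$, and let $z_1,\dots,z_{n-1}$ be elements of a group such that $z_r$ and $z_s$ commute when $|r-s|\ge2$. Suppose that any three consecutive ones are the images of $z_{12},z_{23},z_{34}$ under a homomorphism from $\UT_4(\Z)$. Then $z_{r,r+1}\mapsto z_r$ extends to a homomorphism from $\UT_n(\Z)$.
\end{lemma}

\begin{proof}
Let $n\ge5$. Induction, applied to the index sets $\{1,\dots,n-1\}$ and $\{2,\dots,n\}$, defines $z_{rs}$ for $(r,s)\ne(1,n)$. It gives all relations which do not involve both $1$ and $n$.

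We show that $z_{1a}$ commutes with $z_{bn}$ for distinct $1<a,b<n$. If $a<b$, they are words in $z_1,\dots,z_{a-1}$ and in $z_b,\dots,z_{n-1}$ respectively, so they commute. For $a>b$ we induct on $a-b$. Choose $c\notin\{1,a,b,n\}$. If $c<a$, write $z_{1a}=[z_{1c},z_{ca}]$, and note that both entries commute with $z_{bn}$. If $c>a$, write $z_{bn}=[z_{bc},z_{cn}]$, and note that both entries commute with $z_{1a}$.

For $1<a<b<n$, the identity (\ref{assoc}) now applies to $z_{1a},z_{ab},z_{bn}$. It shows that $[z_{1a},z_{an}]$ does not depend on $a$, and we call this element $z_{1n}$. Given $(c,d)\ne(1,n)$, choose $a\notin\{1,c,d,n\}$. Both $z_{1a}$ and $z_{an}$ commute with $z_{cd}$, and so $z_{1n}$ does too. This accounts for all the relations.
\end{proof}

\end{document}
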